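\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SLtwo}{SL_2}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The nullcone and the basic invariants\\ of a binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the nullcone of the binary forms of degree $n\ne5,7$ is defined by the invariants of degree at most $2n-2$. For odd $n\ge3$ this is best possible. For even $n$ we obtain $n+12$, where at least $n-1$ is needed. It follows that for $n\ge8$ the basic invariants and covariants have degree less than $2n^2$.
\end{abstract}

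\section{Introduction}
{\bf Invariants}\\[1pt]
Let $V_n$ be the space of complex binary forms of degree $n$. Its algebra of invariants $\oo(V_n)^{\SLtwo}$ is finitely generated (Gordan, 1868). Jordan (1876, 1879) bounded the degrees of the generators; in the version of Kraft \& Weyman \cite{KW} the bound is $2n^6$, and it also holds for covariants. Brouwer \& Popoviciu \cite{nonic,decimic} found the 92 basic invariants for $n=9$ and the 106 for $n=10$. They learned in which degree to stop from a homogeneous system of parameters (hsop), constructed separately for each of the two cases. For general $n$, Han \cite{Han} recently determined the degree sequences of hsops with all degrees at least $4n^3$. This yields a bound of about $4n^4$ for the degrees of the basic invariants.

Here we prove the bound $(n-3)(2n-1)$ for all $n\ge8$, and a similar bound for covariants (Theorem \ref{gen}).

\medskip\noindent
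{\bf The nullcone}\\[1pt]
The {\em nullcone} is the common zero set of the homogeneous invariants of positive degree. Let $\sigma_n$ be the least number such that those of degree at most $\sigma_n$ already define it. An hsop defines the nullcone (Hilbert \cite{Hi}), so the explicit hsop of \cite{nonic} shows that $\sigma_9\le16$. The best earlier bounds for general $n$ that we know of are cubic: Derksen \cite{De} gives $\sigma_n\le2n^3$. (A degree bound for even $n$ is also the subject of an appendix to \cite{planar}, which is not used or compared here.)

Dixmier \cite{Di1}, see also \cite{BDP}, conjectured that there is an hsop of degrees
\[
\begin{array}{ll}
4,6,8,\ldots,2n-2 & \text{for odd } n\ge15,\\
2,4,5,6,6,7,8,\ldots,n-1 & \text{for } n\equiv2 \ (\mathrm{mod}\ 4),\ n\ge18,\\
2,3,4,\ldots,n-1 & \text{for } n\equiv0 \ (\mathrm{mod}\ 4).
\end{array}
\]
Abdesselam \cite{Ab} proved an algebraic independence result related to the last case. The conjecture predicts that $\sigma_n$ equals $2n-2$ for large odd $n$, and $n-1$ for large even $n$.

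We prove the first prediction, and the second up to an additive constant (Theorem \ref{main}). The exact value for even $n$ is not settled here, and neither is the existence of Dixmier's systems of parameters.

\medskip\noindent
{\bf Contents}\\[1pt]
Section 2 fixes notation. Section 3 derives the bound for the basic invariants from the bound for the nullcone, which is stated in Section 4. The latter is proved by looking at the nonzero covariant $(f,f)_i$ of smallest order. Section 5 shows that its order and its rank cannot both be large, and this makes an induction possible when it is not a nullform. When it is a nullform we place its multiple root at infinity, as is done with $(f,f)_8$ in \cite{nonic}, and Section 6 constructs nonzero invariants from initial monomials. Section 7 completes the proof.

\section{Covariants, weights and apolarity}
Write $\sim$ for equality up to a nonzero constant. The {\em transvectants}
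\[
(g,h)_i=\sum_{l=0}^i(-1)^l\binom il\,
\partial_x^{i-l}\partial_y^l g\cdot\partial_x^l\partial_y^{i-l}h
\qquad(0\le i\le\min(m,m'))
\]
are the projections of $V_m\otimes V_{m'}$ onto its irreducible components $V_{m+m'-2i}$ (Clebsch--Gordan). A form in $V_m$ has {\em order} $m$ and {\em spin} $m/2$. A {\em covariant of $f\in V_n$ of degree $d$} is the value at $f$ of an equivariant polynomial map $V_n\to V_m$ that is homogeneous of degree $d$.

The elements of the nullcone are called {\em nullforms}. They are $0$ and the forms with a root of multiplicity $>n/2$, see \cite{Hi}. If $f$ is not a nullform, let $\sigma(f)$ be the least positive degree of a homogeneous invariant that is nonzero at $f$. Thus $\sigma_n=\max\sigma(f)$. If $g$ is a covariant of $f$ of degree $d>0$ and not a nullform, then $\sigma(f)\le d\,\sigma(g)$.

\medskip\noindent
{\bf Weights}\\[1pt]
Fix a point $p$ of the projective line, and take coordinates in which it is $y=0$. The {\em initial monomial} $\ini g$ of a form $g\ne0$ is its monomial $x^\alpha y^\beta$ with smallest $\beta$. The {\em weight} of $g$ at $p$ is $\wt g=(\alpha-\beta)/2$, and $\wt0=-\infty$. So $g$ is a nullform if and only if it has negative weight at some point. Call $g$ {\em pure} if $\alpha\beta=0$.

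Always $\wt(g,h)_i\le\wt g+\wt h$. If $(\ini g,\ini h)_i$ is nonzero, then it is the initial monomial of $(g,h)_i$, up to a constant. We use this in the following cases, where the defining sum has a single nonzero term, and in their mirror images under $x\leftrightarrow y$:
\begin{align}
(x^\alpha y^\beta,x^N)_i&\sim x^{\alpha+N-i}y^{\beta-i}&&(i\le\beta,\ i\le N),\label{t1}\\
(x^\alpha y^\beta,x^\alpha y^\beta)_{2\beta}&\sim x^{2\alpha-2\beta}&&(\alpha\ge\beta),\label{t2}\\
(x^\alpha y^\beta,x^\beta y^\alpha)_{\alpha+\beta}&\sim1.\label{t3}
\end{align}

The {\em quadratic covariants} of $f\in V_n$ are
\[
Q_j=(f,f)_{n-j}\in V_{2j}\qquad(0\le j\le n).
\]
They vanish unless $j\equiv n$ (mod 2). By (\ref{t2}), if $\wt f=w\ge0$, then $Q_{2w}$ is nonzero and pure of weight $2w$. For $f\ne0$, the nonzero $Q_j$ with smallest $j$ is called the {\em lowest covariant} of $f$.

\medskip\noindent
{\bf Apolarity}\\[1pt]
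Put $g\circ f=g(\partial_y,-\partial_x)f$. This operation is equivariant, and $\langle g,h\rangle=g\circ h$ is a nondegenerate invariant bilinear form on each $V_m$. It vanishes when $\wt g+\wt h<0$.

We need Sylvester's theorem, see \cite[\S1.3]{IK}. For $0\ne f\in V_n$ the ideal $\Ann f=\{g\mid g\circ f=0\}$ is generated by two coprime forms $q$, $q'$ of orders $r$ and $n+2-r$, where $r\le n+2-r$. We call $r$ the {\em rank} of $f$. For $0\le e\le n$ the map $V_e\to V_{n-e}$, $g\mapsto g\circ f$, has rank $\min(e+1,n-e+1,r)$. If $q=\prod l_i^{r_i}$ with pairwise nonproportional linear forms $l_i$, then $f=\sum l_i^{\,n-r_i+1}g_i$ with $g_i\in V_{r_i-1}$. Note that $q$ divides every form in $\Ann f$ of order at most $n+1-r$.

\section{The basic invariants}
\begin{theorem}\label{gen}
Let $n\ge8$. The algebra of invariants of $V_n$ is generated in degrees at most $(n-3)(2n-1)$, and for even $n$ also in degrees at most $n^2+9n-25$. The algebra of covariants is generated in degrees less than $2n(n-1)$.
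\end{theorem}

The next proposition allows us to do without an hsop. Its proof is a standard argument with local cohomology; degree bounds of this kind are treated by Chardin \& Symonds \cite{CS}.

\begin{proposition}\label{koszul}
Let $R=\bigoplus_{d\ge0}R_d$ be a finitely generated Cohen--Macaulay algebra of dimension $\delta$, with $R_0=\C$, whose Poincar\'e series has degree $e$ as a rational function. Let $J$ be an ideal generated by homogeneous elements of degree at most $\sigma$, with radical $\mathfrak m=\bigoplus_{d>0}R_d$. Then $R$ is generated in degrees at most $\max(\sigma,\delta\sigma+e)$.
\end{proposition}
\begin{proof}
We have $H^i_{\mathfrak m}(R)=0$ for $i\ne\delta$, and $H^\delta_{\mathfrak m}(R)$ vanishes in degrees $>e$, see \cite[\S\S3.6, 4.4]{BH}. Let $K_\bullet$ be the Koszul complex on the generators of $J$, and tensor it with the \v Cech complex on the same elements. Since $J$ kills the homology of $K_\bullet$, the total complex has the same homology as $K_\bullet$. Taking \v Cech cohomology first, we find that $R/J=H_0(K_\bullet)$ is the homology of $H^\delta_{\mathfrak m}(K_\bullet)$ at the term $H^\delta_{\mathfrak m}(K_\delta)$. Now $K_\delta$ is free on generators of degree at most $\delta\sigma$. Hence $R_d\subseteq J$ for $d>\delta\sigma+e$. If also $d>\sigma$, then $R_d$ is spanned by products of elements of smaller degree.
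\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Both algebras are Cohen--Macaulay \cite{HoRo}. For the invariants, $\delta=n-2$ and $e=-(n+1)$, see \cite{Spr}. Apply the proposition with the bounds for $\sigma_n$ of Theorem \ref{main} below.

The algebra of covariants is $\oo(V_n\oplus\C^2)^{\SLtwo}$, graded by the degree in $f$. Here $\delta=n$. It has rational singularities \cite{Bo}, so that $e<0$ by \cite{Wa}. Suppose that all covariants of degrees $1,\ldots,2n-2$ vanish at $(f,\xi)$. Then $f$ is a nullform. If $\xi\ne0$, take $\xi=(1,0)$. Since all $Q_j$ vanish at $\xi$, we have $\wt f<0$, and the diagonal torus moves $(f,\xi)$ towards $0$. In either case all covariants of positive degree vanish at $(f,\xi)$, and the proposition applies.
\end{proof}

\section{The nullcone}
\begin{theorem}\label{main}
Let $n\ge3$.
\begin{itemize}
\item[(i)] If $n$ is odd, then $\sigma_n=2n-2$, except that $\sigma_5=12$ and $\sigma_7=20$.
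\item[(ii)] If $n$ is even, then $n-1\le\sigma_n\le\min(2n-2,\,n+12)$.
\end{itemize}
\end{theorem}

The lower bounds are known, cf.~\cite[\S6]{nonic}. If an invariant of degree $d$ is nonzero at $x^{n-i}y^i+y^n$, then $i(d-\beta)+n\beta=nd/2$ for some integer $\beta$, so that $2(n-i)$ divides $d(n-2i)$. For $i=1$ this makes $d$ a multiple of $n-1$, and of $2n-2$ if $n$ is odd. For $i=2$ and $n=5,7$ it makes $d$ a multiple of $6$ and $10$, respectively, and in these two degrees there are no invariants \cite{BDP}.

For $n\le10$ the largest degree in a known hsop gives the following upper bounds. See \cite{GrYo} for $n\le6$ and \cite{Di0,Sh,nonic,decimic} for the other cases.

\begin{center}\begin{tabular}{c|ccccccccc}
$n$ & 2&3&4&5&6&7&8&9&10\\
\hline
$\sigma_n\le$ & 2&4&3&12&10&20&7&16&14
\end{tabular}\end{center}

\noindent
The upper bounds for $n\ge11$ are proved in \S\ref{theproof}.

\section{The quadratic covariants}
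In this section $f\in V_n$ is not a nullform, $r$ is its rank, $q\in\Ann f$ is the generator of order $r$, and $h=Q_a$ is the lowest covariant. Weyman \cite{We} showed that the vanishing of sufficiently many $Q_j$ forces a root of high multiplicity. Lemma \ref{weights} is a statement in the same spirit, in which the $Q_j$ only have small weight.

For $0\le L\le n$ and $P,P'\in V_L$, Clebsch--Gordan gives
\begin{equation}\label{gram}
\langle P\circ f,P'\circ f\rangle=\sum_{j\le L}c_{L,j}\,\langle(P,P')_{L-j},Q_j\rangle
\end{equation}
with certain constants $c_{L,j}$. The left-hand side vanishes for all $P'$ if and only if $P\circ f\in\Ann f$.

\begin{lemma}\label{ra}
We have $r>a$.
\end{lemma}
\begin{proof}
Let $l$ be a linear factor of $q$. The form $(q/l)\circ f$ is nonzero and is killed by $l$, so it is a multiple of $l^{\,n+1-r}$. If $r\le a$, then it lies in $\Ann f$ by (\ref{gram}), and hence is divisible by $q$. Then $q\sim l^r$ and $r\le n+1-r$, so that $f$ has a root of multiplicity at least $n+1-r>n/2$, a contradiction.
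\end{proof}

\begin{lemma}\label{weights}
Let $p$ have multiplicity $\mu\ge0$ as a root of $f$. Let $v$, $L$ be integers with $\mu<v$ and $v-1\le L\le n$. If $\wt Q_j\le-v$ for all $j\le L$, then $2L+v\le n$.
\end{lemma}
\begin{proof}
Use (\ref{gram}) on $V_{i+l}$ with $P=x^ly^i$. Since $\wt P+\wt P'\le l$, we find
\begin{equation}\label{ann}
\partial_x^i\partial_y^lf\in\Ann f\qquad\text{for } l<v,\ i+l\le L.
\end{equation}
If $r>L$, then the $v$ forms in (\ref{ann}) with $i+l=L$ are linearly independent, and they lie in $V_{n-L}\cap\Ann f$, which has dimension $n-2L$. This is the claim.

Let $r\le L$. The hypothesis forces $Q_j=0$ for $j<v$, so $r>a\ge v$. The forms in (\ref{ann}) with $i+l\ge r-1$ are divisible by $q$. One of them, $\partial_x^{L-\mu}\partial_y^\mu f$, does not vanish at $p$. Hence $p$ is not a root of $q$, and $r\le n-L\le n-r$. Since $f$ is not a nullform, $q$ has at least two distinct roots.

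Let $\zeta$ be a root of $q$, of multiplicity $r_\zeta$. For $r-v\le i\le L-v+1$, all partial derivatives of order $v-1$ of $\partial_x^if$ are divisible by $q$. By Euler's formula, $\partial_x^if$ vanishes at $\zeta$ with multiplicity at least $r_\zeta+v-1$. Putting $y=1$, we see that the nonzero polynomial $\partial_x^{r-v}f$ vanishes at $\zeta$ with multiplicity at least $r_\zeta+L-r+v$. Summing over $\zeta$ gives $r+2(L-r+v)\le n-r+v$, as desired.
\end{proof}

\begin{corollary}\label{third}
We have $3a\le n+2$.
\end{corollary}
\begin{proof}
If $a>0$, take $p$ with $\mu=0$, and $v=a$, $L=a-1$.
\end{proof}

Let $U_i$ be the span of the products of at most $i$ elements of $\mathfrak{sl}_2$ in its enveloping algebra. Identify $\mathfrak{sl}_2$ with $V_2$. Multiplication of forms gives a surjective equivariant map $U_i\to U_i/U_{i-1}=S^iV_2\to V_{2i}$. We write it as $X\mapsto\bar X$; it is compatible with products. The module $U_i$ contains $V_{2i}$ once, and contains no $V_{2j}$ with $j>i$. Hence, for $X\in U_i$ with $i\le n$, and $g,g'\in V_n$,
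\begin{equation}\label{env}
\langle g,Xg'\rangle=\sum_{j\le i}\langle X_j,(g,g')_{n-j}\rangle,\qquad X_i=c_i\bar X,
\end{equation}
where the maps $X\mapsto X_j\in V_{2j}$ are equivariant. Here $c_i\ne0$, because $X=(y\partial_x)^i$ acts nontrivially on $V_n$ and has $X_j=0$ for $j<i$.

\begin{lemma}\label{rank}
If $h$ has rank at least $t$, then $t(a+1)-\lfloor t^2/2\rfloor\le n+1$.
\end{lemma}
\begin{proof}
Let $X\in U_i$ and $Y\in U_{i'}$. The elements of $\mathfrak{sl}_2$ are skew for $\langle\ ,\,\rangle$. By (\ref{env}), the number $\langle Xf,Yf\rangle$ is zero if $i+i'<a$, and equals $(-1)^ic_a\langle\bar X\bar Y,h\rangle$ if $i+i'=a$. So $U_{i-1}f$ is orthogonal to $U_{a-i}f$, while the pairing of $U_if$ with $U_{a-i}f$ has the same rank as the map $g\mapsto g\circ h$ on $V_{2i}$. Therefore (with $U_{-1}=0$)
\[
\dim U_if-\dim U_{i-1}f\ge\min(2i+1,\,2a-2i+1,\,t)\qquad(0\le i\le a).
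\]
The left-hand sides add up to at most $n+1$. Since $t\le a+1$, the right-hand sides add up to $t(a+1)-2\lfloor t^2/4\rfloor$.
\end{proof}

\section{Invariants from initial monomials}
Again $f\in V_n$ is not a nullform. All weights are taken at one point $p$.

\begin{lemma}\label{close}
Consider a list of nonzero covariants of $f$, with repetitions allowed, of total degree $D>0$ and total weight $0$.
\begin{itemize}
\item[(i)] We have $\sigma(f)\le2D$.
\item[(ii)] Group equal members into pairs as far as possible. Let $B$ be the sum of $\mathrm{spin}+|\mathrm{weight}|$ over the members that are neither paired nor pure. Let $W$ be the sum of all positive weights in the list. If $B\le2W$, then $\sigma(f)\le D$.
\item[(iii)] Suppose that the list is $g,M,Y$, where $\ini g=x^\lambda y^\nu$, $\ini M=x^\alpha y^\beta$, $\ini Y=y^N$, and $0\le\alpha-\nu\le N$. Then $\sigma(f)\le D$.
\end{itemize}
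\end{lemma}
\begin{proof}
(i). The initial monomial of the product is a power of $xy$. Apply (\ref{t2}).

(ii). Use (\ref{t2}) to replace each pair by a pure covariant with the same total degree and weight. Let $X$ and $Y$ be the products of the pure members of nonnegative and of negative weight, respectively, and let $M$ be the product of the other members. Write $\ini X=x^N$, $\ini Y=y^{N'}$, $\ini M=x^\alpha y^\beta$. Then $N-\beta=2W-B\ge0$. By (\ref{t1}), $(M,X)_\beta$ has initial monomial $x^{\alpha+N-\beta}=x^{N'}$. So $((M,X)_\beta,Y)_{N'}\ne0$.

(iii). By (\ref{t1}), $(M,Y)_{\alpha-\nu}$ has initial monomial $x^\nu y^\lambda$. Apply (\ref{t3}).
\end{proof}

\begin{lemma}\label{minusone}
Let $g$ be a covariant of $f$ of degree $d>0$, integral spin $j$ and weight $u\ge0$. Let $g'$ be a covariant of degree $d'$ with $\ini g'=x^cy^{c+2}$, where $c\ge1$. If there is an integer $s\equiv u$ {\rm(mod 2)} with
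\[
sc\ge j-u\quad\text{and}\quad s(c+2)\le j+u,
\]
then $\sigma(f)\le d+d'u$. For $c=1$ such an $s$ exists when $2u\ge j+2$.
\end{lemma}
\begin{proof}
The inequalities imply $0\le s\le u$. Apply Lemma \ref{close}(iii) with $M=(g')^s$, and with $Y$ the product of $(u-s)/2$ factors $(g',g')_{2c}$. For the last statement take $s=j-u$ or $s=j-u+1$.
\end{proof}

\begin{lemma}\label{even}
Let $n=2k\ge12$ and $w=\wt f$. Suppose that $Q_b\ne0$ has weight $-v<0$, and that $3b\le n+2$ or $b<w$. Then $\sigma(f)\le\max(v+2w,\,n+4)$.
\end{lemma}
\begin{proof}
Take $v$ copies of $f$ and $w$ copies of $Q_b$, so that $D=v+2w$ and $W=vw$. By Lemma \ref{close}(i) we may assume $v+2w\ge k+3$. Since $v\le b\le k-1$, we have $w\ge2$. If $v=2$, then $B\le b+2\le2w\le2W$. If $v\ge3$, then
\[
B\le k+w+b+v\le3v+5w-7\le2vw,
\]
because $(2v-5)(2w-3)\ge1$. In both cases Lemma \ref{close}(ii) applies.

Let $v=1$, and put $c=b-1$, $\mu=k-w$. Then $c\ge1$ since $b$ is even, and $w\ge\mu+2$. By Lemma \ref{minusone} it suffices to find $s\equiv w$ (mod 2) with $sc\ge\mu$ and $s(c+2)\le k+w$.

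If $\mu>c$, put $t=\lceil\mu/c\rceil\ge2$. Then
\[
k+w\ge3\mu+4\ge3(t-1)c+7\ge(t+1)(c+2),
\]
and $s=t$ or $s=t+1$ will do. If $\mu\le c$ and $w$ is odd, take $s=1$. If $\mu\le c$ and $w$ is even, take $s=2$; we then need $k+w\ge2b+2$. This is clear if $b<w$. Otherwise use $k\ge3b/2-1$ and $w\ge k/2+1$. For $b\le4$ we have $k\ge6$, $w\ge4$. For $b=6$ we have $k\ge8$, $w\ge6$. For $b\ge8$ we have $k+w\ge9b/4-1/2>2b+1$.
\end{proof}

\begin{corollary}\label{evennull}
If $n$ is even and the lowest covariant $Q_a$ of $f$ is a nullform, then $\sigma(f)\le n+\max(a,4)$.
\end{corollary}
\begin{proof}
For $n\le10$ use the table. Otherwise use Corollary \ref{third} and Lemma \ref{even}.
\end{proof}

Call $h\in V_{2a}$ {\em exceptional} if in suitable coordinates $h=\alpha x^{2a-1}y+\beta y^{2a}$ with $\alpha\beta\ne0$. For $a\ge3$ we then have $(h,h)_{2a-2}\sim xy^3$.

\begin{lemma}\label{three}
Let $h\in V_{2a}$, where $a\ge4$, have rank at most $3$ and not be a nullform. Then $\sigma(h)\le6$ or $h$ is exceptional. In both cases $\sigma(h)\le2a-1$.
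\end{lemma}
\begin{proof}
The generator $q$ of $\Ann h$ is not a power of a linear form. If $q=l_1l_2$, we can write $h=l_1^{2a}+l_2^{2a}$, and $(h,h)_{2a}\ne0$.

If $q$ has three distinct roots, we can write $h=l_1^{2a}+l_2^{2a}+l_3^{2a}$. The map $P\mapsto P\circ h$ takes $V_2$ bijectively onto the span of the $l_i^{2a-2}$. Their Gram matrix is symmetric, with zero diagonal and all other entries nonzero, so it is nonsingular. Hence the determinant of the form $\langle P\circ h,P'\circ h\rangle$ on $V_2$ is nonzero. It is an invariant of degree 6.

Finally, if $q=x^2y$, then $h=\gamma x^{2a}+\alpha x^{2a-1}y+\beta y^{2a}$ with $\alpha\beta\ne0$. If $\gamma\ne0$, then $(h,h)_{2a}\ne0$. Otherwise $h$ is exceptional. Lemma \ref{minusone}, applied to the covariants $h$ and $(h,h)_{2a-2}$ of $h$, then gives $\sigma(h)\le1+2(a-1)$.
\end{proof}

\begin{corollary}\label{small}
We have $\sigma_{12}\le16$ and $\sigma_{16}\le22$.
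\end{corollary}
\begin{proof}
The lowest covariant $h$ has even spin $a$, with $a\le4$ and $a\le6$, respectively. If $h$ is a nullform, apply Corollary \ref{evennull}. Otherwise $\sigma(f)\le2\sigma(h)$, and $\sigma(h)\le7$ if $a\le4$. If $n=16$ and $a=6$, then $h$ has rank at most 3 by Lemma \ref{rank}, so that $\sigma(h)\le11$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{theproof}
Let $n\ge11$, and assume the theorem for smaller $n$. Let $f\in V_n$ not be a nullform, and let $h=Q_a$ be its lowest covariant. If $a=0$, then $\sigma(f)=2$. So let $1\le a\le(n+2)/3$.

In \S\ref{notnull} and \S\ref{oddnull} we prove $\sigma(f)\le2n-2$, except when $n$ is even and $h$ is a nullform. In that case this inequality follows from Corollary \ref{evennull}. The bound $n+12$ for even $n$ is proved in \S\S\ref{notnull}, \ref{evencase} and \ref{exc}.

\subsection{The lowest covariant is not a nullform}\label{notnull}
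We have $\sigma(f)\le2\sigma(h)$. If $a\le4$, this is at most 20, which suffices. Let $a\ge5$. If $h$ has rank at most 3, then by Lemma \ref{three} either $\sigma(f)\le12$, or $h$ is exceptional and $\sigma(f)\le4a-2\le2n-2$. For even $n$ we return to the exceptional case in \S\ref{exc}.

Let $h$ have rank at least 4, so that $4a\le n+5$ by Lemma \ref{rank}. Let $h'$ be the lowest covariant of $h$, and $b$ its spin. Then $b$ is even and $3b\le2a+2$, and by Lemma \ref{ra} the rank of $h$ exceeds $b$.

\medskip\noindent
Case 1: $b\le4$. If $h'$ is a nullform, then $\sigma(h)\le2a+4$ by Corollary \ref{evennull}. If not, then $\sigma(h)\le14\le2a+4$ by the table. So $\sigma(f)\le4a+8\le8a-12\le2n-2$. For even $n$ we have $4a\le n+4$, and so $\sigma(f)\le n+12$.

\medskip\noindent
Case 2: $b\ge6$. Now $a\ge8$. Lemma \ref{rank} with $t=7$ and $t=b+1$ gives
\begin{equation}\label{big}
n\ge7a-18\ge38,\qquad n+1\ge(b+1)(a+1)-\tfrac12b(b+2)\ge b^2+\tfrac12b.
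\end{equation}
It suffices to show that $\sigma(f)\le n+12$. If $h'$ is a nullform, then
\[
\sigma(f)\le4a+2b\le(16a+4)/3\le7a-12\le n+6.
\]
Otherwise $\sigma(f)\le4\sigma(h')$. If $h'$ has rank at most 3, this is at most $8b-4\le n+12$. If $h'$ has rank at least 4, then Lemma \ref{rank}, applied to $h$, gives $a\ge2b-2$. Then (\ref{big}) yields $n+12\ge\frac32b^2+10$. This is at least $4\sigma_{2b}$: for $b=6,8$ by Corollary \ref{small}, and for $b\ge10$ since $\sigma_{2b}\le4b-2$ by induction.

\subsection{The lowest covariant is a nullform, $n$ odd}\label{oddnull}
Write $n=2\ell+1$, and suppose that $\sigma(f)>2n-2$. Choose $p$ such that $\wt h<0$, and let $\mu$ be its multiplicity as a root of $f$. Among the nonzero $Q_j$ with $j\le\ell+1$ and negative weight choose one, $Q^-$, of weight $-v$ with $v$ minimal. Then $v\le a\le(n+2)/3$.

There is a quadratic covariant $Q^+$ of weight $u\ge0$ with $u+v\le n-1$ that is pure or has spin at most $\ell+1$. Indeed, if $v\le\mu$, take the pure covariant $Q_{n-2\mu}$. If $v>\mu$, put $L=\lfloor(n-v)/2\rfloor+1$, so that $v-1\le L\le\ell+1$ and $2L+v>n$. By Lemma \ref{weights} some $Q_j$ with $j\le L$ has weight $u>-v$. Then $u\ge0$ by the choice of $v$, and $u+v\le L+v\le n-1$.

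Take $v$ copies of $Q^+$ and $u$ copies of $Q^-$. Then $D=2(u+v)\le2n-2$ and $W=uv$. By Lemma \ref{close}(i) we have $u+v\ge\ell+1$, and hence $u\ge2$. The contribution of $Q^-$ to $B$ is at most $u+2v$, and is zero if $u$ is even. That of $Q^+$ is at most $2u+v$, and is zero if $v$ is even or $Q^+$ is pure. Now
\[
u+2v\le2uv,\qquad 2u+v\le2uv\ \ (v\ge2),\qquad 3(u+v)\le2uv\ \ (u,v\ge3).
\]
So Lemma \ref{close}(ii) gives a contradiction, unless $v=1$ and $Q^+$ is not pure.

In this remaining case $\mu=0$, and $Q^+=Q_{\ell+1}$ has weight $\ell$. In particular $\ell$ is even, and $\ell\ge6$. Apply Lemma \ref{close} to one $Q_j$ together with copies of $Q^-$. Part (i) shows that no $Q_j$ has weight in $\{0,\ldots,\ell-1\}$, so that $\wt Q_j<0$ for $j\le\ell$. Part (ii) then shows that $\wt Q_j<j$ for all $j<n$.

These conditions determine $f$. After scaling, write $f=\varphi(y\partial_x)x^n$, where $\varphi(t)\in\C[t]/(t^{n+1})$ and $\varphi(0)=1$. The operator $y\partial_y$ on $V_n$ corresponds to $\theta=t\,d/dt$. It comes from an element $X\in U_1$ with $\bar X\sim xy$. Since $y\partial_x$ is skew, the coefficient of $t^{n-s}$ in $\varphi(-t)\,\theta^l\varphi(t)$ is a nonzero multiple of $\langle f,(y\partial_x)^s(y\partial_y)^lf\rangle$. For $s+l\le n$ this is, by (\ref{env}), a linear combination of the coefficients of $x^{j+s}y^{j-s}$ in the $Q_j$ with $s\le j\le s+l$, and the one with $j=s+l$ occurs with a nonzero factor.

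For $l=0$ we obtain $\varphi(-t)\varphi(t)=1$. So $\kappa=\theta\varphi/\varphi$ is represented by an odd polynomial of degree at most $n$, and
\[
\varphi(-t)\,\theta\varphi(t)=\kappa,\qquad\varphi(-t)\,\theta^2\varphi(t)=\theta\kappa+\kappa^2.
\]
A substitution $x\mapsto x+\lambda y$ preserves weights and multiplies $\varphi$ by $e^{\lambda t}$, so we may assume that $\kappa$ has no linear term. For $l=1$ we find that $\kappa$ has degree exactly $\ell+1$. For $l=2$ we find that $\kappa^2$ has no term $t^i$ with $\ell+3\le i\le n$. If $\kappa$ had a second highest term $t^e$, then $3\le e\le\ell-1$, and $t^{\ell+1+e}$ would occur in $\kappa^2$. Hence $\kappa\sim t^{\ell+1}$, and
\[
f=x^n+\gamma x^\ell y^{\ell+1},\qquad\gamma\ne0.
\]
Only the second monomial contributes to $Q_3=(f,f)_{2\ell-2}$. The defining sum has three nonzero terms, and gives
\[
Q_3\sim\Bigl(\frac14-\frac{\ell-1}{6\ell}\Bigr)x^2y^4\ne0.
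\]
Lemma \ref{minusone} with $g=Q_{\ell+1}$, $g'=Q_3$ and $s=2$ now gives $\sigma(f)\le n+1$, a contradiction. This completes the proof of part (i) of the theorem.

\subsection{The lowest covariant is a nullform, $n$ even}\label{evencase}
Write $n=2k$, and suppose that $\sigma(f)>n+12$. Choose $p$ such that $\wt h=-v<0$, and put $w=\wt f$, $\mu=k-w$. By Lemma \ref{even} we have $v+2w>n+12$. Thus
\[
2\mu+13\le v\le a\le(n+2)/3,
\]
and in particular $n\ge38$ and $w>n/3>2\mu+3$.

Apply Lemma \ref{weights} with $L=w-1$ and with $2\mu+3$ in place of $v$. Since $2L+2\mu+3=n+1$, some $Q_j$ with $j<w$ has weight $u\ge-2\mu-2$. If $u<0$, then $\sigma(f)\le n+4$ by Lemma \ref{even}. If $u=0$, then $\sigma(f)\le4$. So $0<u<w$.

We use a list with $\alpha$ copies of $f$, $\beta$ copies of $Q_j$ and $\gamma$ copies of $h$, where $W=\alpha w+\beta u=\gamma v$. Its degree is $D=\alpha+2\beta+2\gamma$.

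\medskip\noindent
Case 1: $u\not\equiv w$ (mod $v$). We can arrange that $1\le\alpha+\beta\le(v+1)/2$. Indeed, if $\gcd(v,w)>1$, take $\alpha=v/\gcd(v,w)$ and $\beta=0$. Otherwise $u\equiv cw$ with $0\le c<v$ and $c\ne1$. If $c=0$, take $\alpha=0$ and $\beta=1$. If $c\ge2$, write $v=\beta c+\alpha$ with $0\le\alpha<c$. Then $\alpha\le\beta(c-2)+1$, which is the required inequality. Now
\[
D\le(v+1)(1+k/v)\le\tfrac13(n+5)+\tfrac12n+\tfrac1{26}n<n.
\]
So by Lemma \ref{close}(ii) we must have
\[
2W<B\le(k+w)+(j+u)+(a+v)<8n/3.
\]
But then $D<v+1+8n/(3v)$. This expression is convex in $v$, and it is at most $n/2+6$ both for $v=13$ and for $v=(n+2)/3$. Lemma \ref{close}(i) gives a contradiction.

\medskip\noindent
Case 2: $u\equiv w$ (mod $v$). Take $\alpha=0$, $\beta=v$, $\gamma=u$. Since $u+v\le w$, we have $D=2(u+v)\le n$. By Lemma \ref{close}(i), $4(u+v)\ge n+14$.

If $u=1$, then $2v>k$, so that $w=v+1$ and $v+2w=3v+2\le n+4$, a contradiction. If $u=2$, then $B\le j+2\le4v=2W$. If $u\ge3$, then $B<\frac56n+u+v$, while $(u-3)(v-3)\ge0$ gives
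\[
2W-(u+v)\ge5(u+v)-18\ge\tfrac54n-\tfrac12>\tfrac56n.
\]
In the last two cases Lemma \ref{close}(ii) gives a contradiction.

\subsection{The lowest covariant is exceptional, $n$ even}\label{exc}
Let $n=2k$ and $a\ge5$, and suppose that $\sigma(f)>n+12$. Since $\sigma(f)\le4a-2$, we have $4a\ge n+16$. In suitable coordinates $h$ is a combination of $x^{2a-1}y$ and $y^{2a}$ with nonzero coefficients. Then $\wt h=a-1$, and $h'=(h,h)_{2a-2}\sim xy^3$ is a covariant of $f$ of degree 4 and weight $-1$.

One of the covariants $(f,h)_i$ with $2a-2\le i\le2a$ is nonzero. For otherwise Clebsch--Gordan gives $(P\circ h)\circ f=0$ for all $P\in V_2$. Taking $P=x^2$ we get $\partial_x^{2a-2}f=0$, so that $w=\wt f$ satisfies $k+w\le2a-3$. Since $Q_{2w}\ne0$, this gives $a\le2w\le4a-6-n$, contrary to Corollary \ref{third}.

So there is a nonzero covariant $g$ of degree 3 and spin $j\le k-a+2$. Note that $j\le a-6$ and $4j\le n-8$.

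\medskip\noindent
Case 1: $\wt g=u\ge0$. Use $g$ and $u$ copies of $h'$. If $2u\ge j+2$, then $\sigma(f)\le3+4u<n$ by Lemma \ref{minusone}. Otherwise $\sigma(f)\le6+8u\le4j+10\le n+2$ by Lemma \ref{close}(i).

\medskip\noindent
Case 2: $\wt g=-u<0$. Write $a-1=\beta u+\gamma$ with $1\le\gamma\le u$; then $\beta\ge1$. Choose $\varepsilon\in\{0,1\}$ and $s\in\{1,2\}$ with $\varepsilon\equiv\beta$ and $s\equiv\gamma$ (mod 2). Put $M=g^\varepsilon(h')^s$. Using (\ref{t2}), combine $\beta-\varepsilon$ copies of $g$ and $\gamma-s$ copies of $h'$ into a covariant $Y$ with $\ini Y=y^N$, where $N=2(a-1-\varepsilon u-s)$. The exponent of $x$ in $\ini M$ is $\alpha=s+\varepsilon(j-u)$, and $0\le\alpha-1\le N$ since $u\le j\le a-6$. Lemma \ref{close}(iii), applied to $h,M,Y$, gives
\[
\sigma(f)\le2+3\beta+4\gamma.
\]
For $u=1$ the right-hand side is $3a$. For $u\ge2$ we have $\beta\le(a-1-\gamma)/2$ and $\gamma\le(a-1)/2$, so it is at most $2+\frac{11}4(a-1)\le3a$. Thus $\sigma(f)\le n+2$.

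\medskip
Both cases contradict the assumption, and Theorem \ref{main} is proved. \qed

\end{document}
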